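\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}

\title[Least area of $\lambda$-hypersurfaces]{Complete $\lambda$-hypersurfaces of least area}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
\noindent For every $n\geq 2$ and every real number $\lambda$, we prove that a round sphere has the least area among compact embedded $\lambda$-hypersurfaces in $\R^{n+1}$. More generally, we minimize $\int_M e^{-\beta|X|^2/2}d\mu$ among properly embedded $\lambda$-hypersurfaces other than hyperplanes. The smaller of the two round $\lambda$-spheres is the unique minimizer when $\beta$ is below an explicit value, and the larger one is the unique minimizer when $\beta$ is above another. No condition on curvature, topology or stability is imposed. We deduce a dimension-free gap for all non-planar critical points of the Gaussian isoperimetric problem. The case $\lambda=0$ is the entropy inequality conjectured by Colding, Ilmanen, Minicozzi and White. We also answer two questions of Cheng and Wei on stable $\lambda$-hypersurfaces in the negative.
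\end{abstract}

\maketitle

\footnotetext{2020 \textit{Mathematics Subject Classification}: 53C42, 53E10, 49Q20.}
\footnotetext{{\it Key words and phrases}: $\lambda$-hypersurfaces, weighted area, self-shrinkers, Lorentz transformations, min-max method.}

\section{Introduction}

\noindent
Let $X:M\to\R^{n+1}$ be a hypersurface with unit normal vector $N$ and mean curvature $H$, the sign being fixed by $\Delta X=HN$. It is called a {\it $\lambda$-hypersurface} if
\begin{equation}\label{eq:lam}
H+\langle X,N\rangle=\lambda
\end{equation}
for a constant $\lambda$. Cheng and Wei \cite{CW} introduced these hypersurfaces as the critical points of the weighted area under weighted volume-preserving variations. They are also the critical points of the Gaussian isoperimetric problem \cite{MR}. For $\lambda=0$ they are the self-shrinkers, which model the singularities of the mean curvature flow. Reversing $N$ changes the sign of $\lambda$. Up to orientation, the round spheres which satisfy \eqref{eq:lam} are the centered spheres $S^n(r_-)$ and $S^n(r_+)$, where
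$$
r_\pm=\tfrac12\bigl(\sqrt{\lambda^2+4n}\pm|\lambda|\bigr).
$$

\noindent
Among compact self-shrinkers the round sphere is singled out in three ways: by mean convexity (Huisken \cite{H}), by stability (Colding and Minicozzi \cite{CM}), and by having the least weighted area (Colding, Ilmanen, Minicozzi and White \cite{CIMW}). The first characterization fails for $\lambda\neq0$. Chang \cite{C} and Cheng, Lai and Wei \cite{CLW1} found non-round convex examples with $\lambda<0$, and non-round mean convex examples with $\lambda>0$ are given in \cite{CLW2}. Cheng and Wei asked whether the second one survives \cite[Problem 6.1 and Remark 7.2]{CW}, and we shall see in section 8 that it does not.

\noindent
The purpose of this paper is to prove that a characterization by least area holds for every $\lambda$, and that it holds among non-compact hypersurfaces as well. For $\beta\geq0$, put
$$
Z_\beta(M)=\int_M e^{-\frac{\beta|X|^2}{2}}d\mu .
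$$

\begin{theorem}\label{thm:main}
Let $M$ be a connected properly embedded $\lambda$-hypersurface in $\R^{n+1}$, $n\geq2$, which is not a hyperplane.
\begin{enumerate}
\item If $0\leq\beta\leq r_-^2/n$, then $Z_\beta(M)\geq Z_\beta(S^n(r_-))$.
\item If $\beta\geq r_+^2/n$, then $Z_\beta(M)\geq Z_\beta(S^n(r_+))$.
\end{enumerate}
In each case, equality holds only for the sphere on the right-hand side.
\end{theorem}

\noindent
We write $\omega_n$ for the area of $S^n(1)$. The case $\beta=0$ reads as follows.

\begin{corollary}\label{cor:area}
Every compact embedded $\lambda$-hypersurface in $\R^{n+1}$, $n\geq2$, has area at least $\omega_nr_-^n$. Only $S^n(r_-)$ has area equal to $\omega_nr_-^n$.
\end{corollary}

\noindent
For the remaining values of $\beta$ we have a lower bound as well. Put
$$
\rho(x)=(2\pi)^{-\frac n2}e^{-\frac{|x|^2}2},\qquad F(M)=\int_M\rho\,d\mu,\qquad
\Lambda_n=F(S^n(\sqrt n))=\omega_n\Bigl(\frac{n}{2\pi e}\Bigr)^{\frac n2}.
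$$
A hyperplane through the origin has $F=1$. By Stone \cite{St}, $\Lambda_n$ decreases strictly to $\sqrt2$, and $\Lambda_2=4/e<3/2<\Lambda_1$.

\begin{theorem}\label{thm:beta}
Let $M$ be as in Theorem \ref{thm:main}. Then, for every $\beta>0$,
\begin{equation}\label{eq:beta}
Z_\beta(M)\geq\omega_n(n\beta)^{\frac n2}\exp\Bigl(\frac n2-n\beta-\frac{\beta\lambda^2}2\Bigr).
\end{equation}
In particular, $F(M)\geq\Lambda_ne^{-\lambda^2/2}$. Thus the weighted area of $M$ is more than $\sqrt2$ times that of a hyperplane with the same $\lambda$.
\end{theorem}

\noindent
Let $\Phi(s)=(2\pi)^{-1/2}\int_s^\infty e^{-t^2/2}dt$, and define $I$ by $I(\Phi(s))=e^{-s^2/2}$. The Gaussian isoperimetric inequality says that the boundary of a domain of Gaussian measure $v$ has $F\geq I(v)$, with equality for half-spaces. All other critical points stay away from this value, uniformly in $n$ and $\lambda$.

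\begin{corollary}\label{cor:iso}
Let $M$ be as in Theorem \ref{thm:main}, and let $v\leq1/2$ be the smaller of the Gaussian measures of its two sides. Then
$$
F(M)\geq\Lambda_nI(v/\Lambda_n)\geq\sqrt2\,I(v/\sqrt2).
$$
\end{corollary}

\noindent
For comparison, a symmetric pair of parallel hyperplanes has $F=2I(v/2)$, where $v$ is the measure of the region outside them.

\begin{remark}
For $\lambda=0$, Theorem \ref{thm:main} covers all $\beta$. Its case $\beta=1$ says that the sphere has the least entropy among non-flat self-shrinkers. This was conjectured for $n\leq6$ in \cite[Conjecture 0.10]{CIMW}; see also \cite{LZ}. It was proved for compact self-shrinkers in \cite{CIMW}, and for $n=2$ by Bernstein and Wang \cite{BW2}, using a theorem of Brendle \cite{B}. The analogous problem of Solomon and Yau for minimal hypersurfaces of spheres is the subject of the recent preprint \cite{O}, which is not used here. When $|\lambda|\to\infty$, Corollary \ref{cor:area} formally becomes, after rescaling, the classical lower bound for the area of a compact hypersurface of given constant mean curvature.
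\end{remark}

\begin{remark}
For $\lambda\neq0$ we do not determine the minimizers when $r_-^2/n<\beta<r_+^2/n$. Some values of $\beta$ have to be left out of Theorem \ref{thm:main}. Indeed, for $\beta=1$ and large $|\lambda|$, the wider cylinder $S^1(r)\times\R^{n-1}$ has weighted area of order $|\lambda|e^{-\lambda^2/2}$, which is smaller than that of both spheres.
\end{remark}

\noindent
The arguments of \cite{CIMW} and \cite{BW2} rest on the monotonicity of entropy along the flow, and they do not apply when $\lambda\neq0$. We place the graph of $d+\lambda$ in Minkowski space, where $d$ is the signed distance to $M$. Equation \eqref{eq:lam} bounds the weighted area of every section of this graph by a spacelike hyperplane, at every scale $\beta$. Applying the Lorentz group, we obtain a family of hypersurfaces which is topologically non-trivial whenever $M$ is not a hyperplane. We then show that the min-max value of such families is $\Lambda_n$.

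\noindent
Several ingredients come from earlier work. The bound for the sections is an inequality of Heintze--Karcher type \cite{HK}, in the form familiar from null hypersurfaces in relativity \cite{HE}. The action of the Lorentz group is that of classical Laguerre geometry. The plan of combining a canonical family, min-max theory and a classification of solutions of low index is due to Marques and Neves \cite{MN}. Ketover and Zhou \cite{KZ} carried it out for the entropy of closed surfaces, using translations and dilations. We perform the min-max with phase transitions, following Guaraco \cite{G}. The reduction by tangent cones and the treatment of cones are modeled on \cite{BW1} and \cite{Z}.

\noindent
Section 2 contains two elementary lemmas. The family is constructed in section 3, and the min-max is carried out in section 4. In sections 5 and 6 we compute the min-max value. The results stated above are proved in section 7. Section 8 deals with stability.

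\section{Basic properties of $\lambda$-hypersurfaces}

\noindent
We denote by $A=-dN$ the shape operator, by $\kappa_i$ its eigenvalues, and by $S=\sum_i\kappa_i^2$ its squared norm. The symbols $\nabla$ and $D$ stand for differentiation on $M$ and on $\R^{n+1}$. Put
$$
\mathcal Lf=\Delta f-\langle X,\nabla f\rangle,\qquad L=\mathcal L+S+1,\qquad N_b=\langle N,b\rangle\quad(b\in\R^{n+1}).
$$
On a $\lambda$-hypersurface, every function $\psi$ on $\R^{n+1}$ satisfies
\begin{equation}\label{eq:Lpsi}
\mathcal L\psi=\mathrm{tr}_MD^2\psi+\langle\lambda N-X,D\psi\rangle .
\end{equation}
If $\lambda=0$, then (see \cite{CM}, \cite{CW})
\begin{equation}\label{eq:eig}
LH=2H,\qquad LN_b=N_b,\qquad \nabla H=A(X^T).
\end{equation}
A properly immersed $\lambda$-hypersurface has polynomial area growth \cite[Theorem 9.1]{CW}. Hence $Z_\beta(M)<\infty$ for $\beta>0$.

\noindent
The complement of a connected properly embedded hypersurface $M$ has two components. Let $d$ be the distance to $M$, taken positive in the component into which $N$ points and negative in the other. It is a $1$-Lipschitz function. The first lemma is a half-space theorem; compare Cavalcante and Espinar \cite{CE}.

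\begin{lemma}\label{lem:half}
Let $M$ be as in Theorem \ref{thm:main}. For every unit vector $e$, the function $d(x)+\lambda-\langle e,x\rangle$ takes both positive and negative values.
\end{lemma}

\begin{proof}
Suppose that it is non-negative. Then $g(x)=\lambda-\langle e,x\rangle\geq0$ on $K=\{d\leq0\}$. Let $x'$ be the component of $x$ orthogonal to $e$, and put $\psi=g+\varepsilon|x'|^2$ for $\varepsilon>0$. This function is proper on $K$ and has no critical point in $\R^{n+1}$. It therefore attains its minimum over $K$ at a point $X\in M$, where $D\psi=-|D\psi|N$. By \eqref{eq:Lpsi}, at this point,
$$
0\leq\mathcal L\psi\leq2n\varepsilon-g-2\varepsilon|X'|^2-\lambda(|D\psi|-1).
$$
Since $0\leq|D\psi|-1\leq2\varepsilon^2|X'|^2$, we get $g+\varepsilon|X'|^2\leq2n\varepsilon$ for small $\varepsilon$. Letting $\varepsilon\to0$, we see that $M$ meets the hyperplane $\{g=0\}$. At each common point $N=e$. The hyperplane with normal $e$ also satisfies \eqref{eq:lam}, so it coincides with $M$ by the strong maximum principle. This is a contradiction. For the other sign, replace $(N,\lambda,d,e)$ by $(-N,-\lambda,-d,-e)$.
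\end{proof}

\begin{lemma}\label{lem:mono}
For a properly immersed $\lambda$-hypersurface, $e^{\beta r_-^2/2}Z_\beta(M)$ is non-increasing for $0\leq\beta\leq1$, and $e^{\beta r_+^2/2}Z_\beta(M)$ is non-decreasing for $\beta\geq1$.
\end{lemma}

\begin{proof}
Let $\beta>0$, and let $\mathbb E$ denote the average with respect to $e^{-\beta|X|^2/2}d\mu$. Put $u=\langle X,N\rangle$ and $\ell=(\mathbb E|X|^2)^{1/2}$, so that $\partial_\beta\log Z_\beta=-\ell^2/2$. Since $\frac12\Delta|X|^2=n+\lambda u-u^2$, integration by parts gives
$$
\mathbb E\bigl(u^2+\beta|X^T|^2\bigr)=n+\lambda\,\mathbb Eu .
$$
If $\beta\leq1$, then $\ell^2\geq n-|\lambda|\ell$, that is, $\ell\geq r_-$. If $\beta\geq1$, then $\ell^2\leq n+|\lambda|\ell$, that is, $\ell\leq r_+$. The value $\beta=0$ is included by monotone convergence.
\end{proof}

\section{Lorentz transformations and sweepouts}

\noindent
Let $B$ be the open unit ball in $\R^{n+1}$.

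\begin{definition}
A {\rm sweepout} is a family of $1$-Lipschitz functions $w_a:\R^{n+1}\to\R$, $a\in\overline B$, such that $w_a(y)$ is continuous in $(a,y)$, and $w_a(y)=-\langle a,y\rangle$ when $|a|=1$. It has {\rm height at most} $C$ if
\begin{equation}\label{eq:height}
\int_{\R^{n+1}}\psi(w_a)\rho\,dy\leq C\int_\R\psi(\tau)\,d\tau
\end{equation}
for all $a\in B$ and all Borel functions $\psi\geq0$.
\end{definition}

\noindent
For $|a|=1$, inequality \eqref{eq:height} always holds with $C=1$.

\noindent
We shall need sweepouts for certain cones as well. A {\it regular cone} is the cone, without its vertex, over a compact connected embedded minimal hypersurface $\Gamma\subset S^n(1)$ which is not totally geodesic. It satisfies \eqref{eq:lam} with $\lambda=0$. Every non-zero linear function has mean zero on $\Gamma$ and does not vanish identically there, so it changes sign on $\Gamma$. This has two consequences. The conclusion of Lemma \ref{lem:half} holds for regular cones, and the vertex is not a nearest point of the cone to any $x\neq0$.

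\noindent
We call $M$ {\it admissible} if it is a connected properly embedded hypersurface, or if it is obtained from a regular cone by a small deformation with compact support away from the vertex. In both cases the signed distance $d$ is defined. Looking at a nearest point, we see that every $x\neq0$ can be written as
\begin{equation}\label{eq:near}
x=X+\sigma N,\qquad X\in M,\quad\sigma=d(x),\quad 1-\sigma\kappa_i\geq0\ \text{ for all }i.
\end{equation}

\noindent
Let $M$ be admissible and let $\lambda$ be any real number. In Minkowski space $\R^{n+1}\times\R$, with the quadratic form $|x|^2-t^2$, consider
$$
\mathcal G=\{(x,d(x)+\lambda):x\in\R^{n+1}\}.
$$
For $a=|a|e\in B$, where $|e|=1$, put $c_a=(1-|a|^2)^{-1/2}$. Writing $y=y'+y_1e$ with $y'\perp e$, define the Lorentz transformation
$$
T_a(y,\tau)=\bigl(y'+c_a(y_1+|a|\tau)e,\ c_a(\tau+|a|y_1)\bigr).
$$
It depends continuously on $a$. If $(x,t)=T_a(y,\tau)$, then $\tau=c_a(t-\langle a,x\rangle)$.

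\noindent
Along the line $\tau\mapsto T_a(y,\tau)$, the function $t-d(x)$ increases at a rate at least $c_a(1-|a|)$. Hence there is exactly one number $w_a(y)$ such that
$$
T_a(y,w_a(y))\in\mathcal G,
$$
and it is continuous in $(a,y)\in B\times\R^{n+1}$. A function is $1$-Lipschitz exactly when no two points of its graph are timelike separated. So $w_a$ is $1$-Lipschitz.

\begin{lemma}\label{lem:bdry}
Assume that $d+\lambda-\langle e,\cdot\rangle$ changes sign for every unit vector $e$. Then $\{w_a\}$ extends to a sweepout.
\end{lemma}

\begin{proof}
Let $a\to e_0$ with $|e_0|=1$. Since all $w_a$ are $1$-Lipschitz, it suffices to show that $w_a(y)\to-\langle e_0,y\rangle$ for each $y$. Fix $\tau$, and put $(x,t)=T_a(y,\tau)$ and $x_1=\langle x,e\rangle$. Then $x-x_1e$ is bounded, and
$$
t-x_1=c_a(1-|a|)(\tau-y_1)\to0 .
$$
If $\tau>-\langle e_0,y\rangle$, then $x_1\to+\infty$. Choose $q$ with $d(q)+\lambda<\langle e_0,q\rangle$. We have
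$$
d(x)+\lambda\leq d(q)+\lambda+|x-q|=d(q)+\lambda-\langle e_0,q\rangle+t+o(1).
$$
Thus $w_a(y)<\tau$ for $a$ close to $e_0$. If $\tau<-\langle e_0,y\rangle$, then $x_1\to-\infty$. Choose $q$ with $d(q)+\lambda>\langle e_0,q\rangle$. In the same way, $d(x)\geq d(q)-|x-q|$ gives $w_a(y)>\tau$ for $a$ close to $e_0$.
\end{proof}

\noindent
For $X\in M$, $\sigma\in\R$ and $\beta>0$, define
$$
J_\beta(X,\sigma)=e^{\beta\sigma(\lambda-\langle X,N\rangle)}\prod_{i=1}^n(1-\sigma\kappa_i)_+ ,
$$
where $s_+=\max(s,0)$.

\begin{lemma}\label{lem:jac}
For $a\in B$, $\beta>0$ and every Borel function $\psi\geq0$,
$$
\int_{\R^{n+1}}\psi(w_a)e^{-\frac{\beta|y|^2}2}dy\leq
\int_\R\psi(\tau)e^{\frac{\beta(\lambda^2-\tau^2)}2}\int_MJ_\beta(X,\sigma)e^{-\frac{\beta|X|^2}2}d\mu\,d\tau,
$$
where
\begin{equation}\label{eq:sigma}
\sigma=\frac{\tau\sqrt{1-|a|^2}+\langle a,X\rangle-\lambda}{1-\langle a,N\rangle}.
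\end{equation}
\end{lemma}

\begin{proof}
Put $Y(X,\sigma)=(X+\sigma N,\sigma+\lambda)$, and define $y$ and $\tau$ as functions of $(X,\sigma)$ by $T_a(y,\tau)=Y$. Then $\tau=c_a(\sigma+\lambda-\langle a,X+\sigma N\rangle)$, which is \eqref{eq:sigma}. Since $T_a$ preserves the quadratic form,
$$
|y|^2=\tau^2+|X|^2-\lambda^2-2\sigma(\lambda-\langle X,N\rangle).
$$
Let $e_1,\dots,e_n$ be principal directions. The derivatives of $Y$ are $(1-\sigma\kappa_i)(e_i,0)$ and $(N,1)$. Since $\det T_a=1$, the Jacobian of $(X,\sigma)\mapsto y$ is the absolute value of the determinant of these $n+1$ vectors together with $T_a(0,1)=c_a(a,1)$. It equals
$$
c_a(1-\langle a,N\rangle)\prod_i|1-\sigma\kappa_i|=\frac{\partial\tau}{\partial\sigma}\prod_i|1-\sigma\kappa_i| .
$$
By \eqref{eq:near}, all points of $\mathcal G$, with at most one exception, have the form $Y(X,\sigma)$ with $1-\sigma\kappa_i\geq0$ for every $i$. At such a point $\tau=w_a(y)$. The lemma follows from the area formula, after changing the variable $\sigma$ to $\tau$.
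\end{proof}

\noindent
So far equation \eqref{eq:lam} has not been used. When it holds, the arithmetic-geometric mean inequality gives
\begin{equation}\label{eq:amgm}
J_\beta(X,\sigma)\leq e^{\beta\sigma H}\Bigl(1-\frac{\sigma H}n\Bigr)_+^n\leq\max_{s\geq0}s^ne^{n\beta(1-s)}=\beta^{-n}e^{n(\beta-1)} .
\end{equation}
The two ends are equal exactly when $1-\sigma\kappa_i=1/\beta$ for all $i$. Put $m_\beta(X)=\sup_\sigma J_\beta(X,\sigma)$.

\begin{proposition}\label{prop:sweep}
Let $M$ be as in Theorem \ref{thm:main}, or a regular cone with $\lambda=0$. For every $\beta>0$, there is a sweepout of height at most
$$
\Bigl(\frac\beta{2\pi}\Bigr)^{\frac n2}e^{\frac{\beta\lambda^2}2}\int_Mm_\beta\,e^{-\frac{\beta|X|^2}2}d\mu .
$$
In particular, if $\lambda=0$, there is a sweepout of height at most $F(M)$.
\end{proposition}

\begin{proof}
By Lemmas \ref{lem:half} and \ref{lem:bdry}, the functions $y\mapsto\sqrt\beta\,w_a(y/\sqrt\beta)$ form a sweepout. The bound for its height follows from Lemma \ref{lem:jac} by a change of variables. For the last assertion, take $\beta=1$ and use \eqref{eq:amgm}.
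\end{proof}

\section{A min-max theorem for the weighted area}

\noindent
We refer to \cite{A} and \cite{Si} for varifolds. A {\it weak self-shrinker} is a non-zero integral $n$-varifold $V$ in $\R^{n+1}$, with generalized mean curvature vector $-X^\perp$, such that $F(V)=\int\rho\,d\|V\|$ is finite. It satisfies
\begin{equation}\label{eq:first}
\int\bigl(\mathrm{div}_V\xi-\langle X,\xi\rangle\bigr)\rho\,d\|V\|=0
\end{equation}
for all compactly supported $C^1$ vector fields $\xi$.

\begin{theorem}\label{thm:minmax}
There is a constant $\eta=\eta(n)>0$ with the following property. If there is a sweepout of height at most $C$, then there is a weak self-shrinker $V$ with $1+\eta\leq F(V)\leq C$.
\end{theorem}

\noindent
Put $W(s)=(1-s^2)^2/4$, $q(s)=\tanh(s/\sqrt2)$ and $c_0=\int_\R(q')^2=\int_{-1}^1\sqrt{2W}$. Note that $(q')^2=2W(q)$. For a function $v$, let
$$
e_\varepsilon(v)=\frac1{c_0}\Bigl(\frac\varepsilon2|Dv|^2+\frac{W(v)}\varepsilon\Bigr).
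$$
We use the following special case of a theorem of Tonegawa and Tsukamoto \cite[Theorem 2.1]{TT}, which extends one of Hutchinson and Tonegawa \cite{HT}.

\begin{lemma}\label{lem:TT}
Let $U\subset\R^{n+1}$ be a ball, $b$ a smooth vector field on $\overline U$, and $\varepsilon_j\to0$. Assume that $|v_j|\leq1$, that $\int_Ue_{\varepsilon_j}(v_j)\,dy$ is bounded, and that
$$
-\varepsilon_j\Delta v_j+\varepsilon_j^{-1}W'(v_j)=\varepsilon_j\langle b,Dv_j\rangle\quad\text{in }U.
$$
Then a subsequence of the measures $e_{\varepsilon_j}(v_j)dy$ converges to the weight of an integral $n$-varifold in $U$ with generalized mean curvature vector $b^\perp$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:minmax}]
The spaces $L^2$ and $H^1$ are taken with respect to $\rho\,dy$. Recall that the inclusion $H^1\subset L^2$ is compact. On $\mathcal K=\{v\in H^1:|v|\leq1\}$, define
$$
E_\varepsilon(v)=\int e_\varepsilon(v)\rho\,dy,\qquad \mathbf m(v)=\int v(y)\,(y,1)\,\rho\,dy\in\R^{n+2}.
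$$

\noindent
{\bf Step 1.} There are $\eta,\varepsilon_0>0$ such that $\mathbf m(v)=0$ and $\varepsilon<\varepsilon_0$ imply $E_\varepsilon(v)\geq1+\eta$.

\noindent
Otherwise there are $\varepsilon_j\to0$ and $v_j\in\mathcal K$ with $\mathbf m(v_j)=0$ and $\limsup E_{\varepsilon_j}(v_j)\leq1$. By the standard compactness and lower semicontinuity \cite{M}, a subsequence converges almost everywhere to $2\chi_\Omega-1$, where $\int_{\partial^*\Omega}\rho\leq1$. The set $\Omega$ has Gaussian measure $1/2$ and barycenter $0$. It gives equality in the Gaussian isoperimetric inequality, so it is a half-space \cite{CK}. But a half-space has non-zero barycenter. This proves the claim. Fix $\varepsilon<\varepsilon_0$.

\medskip\noindent
{\bf Step 2.} For $p=(a,t)\in\overline B\times\R$, put $v_p=q((w_a-t)/\varepsilon)$. This depends continuously on $p$ in $L^2$. Since $|Dw_a|\leq1$,
$$
E_\varepsilon(v_p)\leq\frac1{c_0\varepsilon}\int q'\Bigl(\frac{w_a-t}\varepsilon\Bigr)^2\rho\,dy .
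$$
By \eqref{eq:height}, this is at most $C$ if $|a|<1$, and at most $1$ if $|a|=1$.

\noindent
We have $|w_a(y)|\leq|y|+C'$ for all $a$. Hence we can choose $t_0$ so large that $E_\varepsilon(v_p)\leq1$ and $t\int v_p\rho\,dy<0$ whenever $|t|=t_0$. If $|a|=1$, then $v_p$ is a strictly decreasing function of $\langle a,y\rangle$, and so $\int v_p\langle a,y\rangle\rho\,dy<0$. Let $P=\overline B\times[-t_0,t_0]$. On $\partial P$ we have shown that $E_\varepsilon(v_p)\leq1$, and that $\mathbf m(v_p)$ is never a non-negative multiple of $p$. Therefore $p\mapsto\mathbf m(v_p)$ has non-zero degree as a map from $\partial P$ to $\R^{n+2}\setminus\{0\}$.

\medskip\noindent
{\bf Step 3.} We find a critical point of $E_\varepsilon$ by the convex splitting scheme. For $v\in\mathcal K$, let $\mathcal Tv\in H^1$ be the minimizer of
$$
E^v(g)=\frac1{c_0}\int\Bigl(\frac\varepsilon2|Dg|^2+\frac{W(v)+W'(v)(g-v)+(g-v)^2}\varepsilon\Bigr)\rho\,dy .
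$$
It solves $2g-\varepsilon^2(\Delta g-\langle y,Dg\rangle)=3v-v^3$. The right-hand side lies in $[-2,2]$, so $\mathcal Tv\in\mathcal K$ by the weak maximum principle. Moreover $\mathcal T$ is continuous from the $L^2$ norm to the $H^1$ norm.

\noindent
Since $W''\leq2$ on $[-1,1]$, we have $E_\varepsilon\leq E^v$ on $\mathcal K$, with equality at $v$. The functional $E^v$ is quadratic and convex. Hence, for $0\leq s\leq1$ and some $c_\varepsilon>0$,
\begin{equation}\label{eq:desc}
E_\varepsilon((1-s)v+s\mathcal Tv)\leq E_\varepsilon(v),\qquad
E_\varepsilon(\mathcal Tv)\leq E_\varepsilon(v)-c_\varepsilon\|\mathcal Tv-v\|_{H^1}^2 .
\end{equation}
For $p\in\partial P$, the energy stays at most $1$ along the segments joining $v_p,\mathcal Tv_p,\mathcal T^2v_p,\dots$. By Step 1, $\mathbf m$ does not vanish along them. So, for each $k$, the map $p\mapsto\mathbf m(\mathcal T^kv_p)$ has non-zero degree on $\partial P$, and it vanishes at some interior point $p_k$ of $P$.

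\noindent
By Step 1 and \eqref{eq:desc}, all the functions $\mathcal T^jv_{p_k}$, $0\leq j\leq k$, have energy in $[1+\eta,C]$. One of them, say $g_k$, satisfies $\|\mathcal Tg_k-g_k\|_{H^1}^2\leq C/(c_\varepsilon k)$. A subsequence of $g_k$ converges in $L^2$ to some $v_\varepsilon\in\mathcal K$. Then $\mathcal Tg_k\to\mathcal Tv_\varepsilon$ in $H^1$. It follows that $\mathcal Tv_\varepsilon=v_\varepsilon$ and that $g_k\to v_\varepsilon$ in $H^1$. Thus $v_\varepsilon$ is a smooth solution of
$$
-\varepsilon\Delta v_\varepsilon+\varepsilon^{-1}W'(v_\varepsilon)=-\varepsilon\langle y,Dv_\varepsilon\rangle,\qquad1+\eta\leq E_\varepsilon(v_\varepsilon)\leq C .
$$

\noindent
{\bf Step 4.} Multiply this equation by $\langle\xi,Dv_\varepsilon\rangle\rho$, where $\xi$ has compact support, and integrate. We get
$$
\int\Bigl(e_\varepsilon(v_\varepsilon)\bigl(\mathrm{div}\,\xi-\langle y,\xi\rangle\bigr)-\frac\varepsilon{c_0}\langle D\xi\,Dv_\varepsilon,Dv_\varepsilon\rangle\Bigr)\rho\,dy=0 .
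$$
Take $\xi=\chi(|y|/R)y$ with a cut-off function $\chi$. Then $|D\xi|$ is bounded independently of $R$, and letting $R\to\infty$ gives
$$
\int|y|^2e_\varepsilon(v_\varepsilon)\rho\,dy\leq C(n)E_\varepsilon(v_\varepsilon).
$$
So no energy escapes to infinity as $\varepsilon\to0$. We apply Lemma \ref{lem:TT} with $b=-y$ on larger and larger balls. A diagonal sequence gives a weak self-shrinker $V$ with $F(V)=\lim E_{\varepsilon_j}(v_{\varepsilon_j})\in[1+\eta,C]$.
\end{proof}

\section{The index of self-shrinkers and deformation of sweepouts}

\noindent
In this section $\lambda=0$. By a {\it regular self-shrinker} we mean a regular cone, or a connected properly embedded self-shrinker which is not a hyperplane. Put
$$
Q(f,g)=\int_M\bigl((S+1)fg-\langle\nabla f,\nabla g\rangle\bigr)\rho\,d\mu,\qquad Q(f)=Q(f,f).
$$
The {\it index} of $M$ is the supremum of the dimensions of the subspaces of $C_c^\infty(M)$ on which $Q$ is positive definite. We may as well use the closure $\mathcal H$ of $C_c^\infty(M)$ in the norm $(\int((S+1)f^2+|\nabla f|^2)\rho\,d\mu)^{1/2}$. The next lemma follows ideas of \cite{CM} and \cite{Z}.

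\begin{lemma}\label{lem:index}
Let $M$ be a regular self-shrinker such that $N_b\not\equiv0$ for all $b\neq0$. If $M$ is a regular cone, or if $H$ changes sign, then the index is at least $n+3$.
\end{lemma}

\begin{proof}
We may assume that the index is finite.

\medskip\noindent
{\bf Case 1: $M$ is properly embedded and $H$ changes sign.}

\noindent
Since the index is finite, $Q(f)\leq0$ for all $f\in C_c^\infty(M)$ supported outside a fixed compact set. We apply this to cut-offs of $(1+|X|^2)^{1/2}$. By polynomial area growth, $\int S(1+|X|^2)\rho\,d\mu<\infty$. We have $|H|\leq|X|$, $|\nabla H|\leq\sqrt S|X|$ and $|\nabla N_b|\leq\sqrt S|b|$. Hence $N_b$ and the positive and negative parts $H^\pm$ of $H$ belong to $\mathcal H$.

\noindent
By \eqref{eq:eig}, $Q(f,H)=2\int fH\rho\,d\mu$ and $Q(f,N_b)=\int fN_b\rho\,d\mu$ for $f\in\mathcal H$. Also $Q(H^+,H^-)=0$. So every $g$ in the span of $H^+$ and $H^-$ satisfies $Q(g)=2\int g^2\rho\,d\mu$, and
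$$
Q(g+N_b)=\int_M\bigl(g^2+(g+N_b)^2\bigr)\rho\,d\mu .
$$
This is positive unless $g=0$ and $b=0$. We obtain a subspace of dimension $n+3$.

\medskip\noindent
{\bf Case 2: $M$ is the cone over $\Gamma$.}

\noindent
Here $n\geq3$, because minimal curves in $S^2(1)$ are geodesics. Let $\kappa$ be the largest eigenvalue of $\Delta_\Gamma+S_\Gamma$, and let $\phi>0$ be its eigenfunction. By Simons \cite{S}, $\kappa\geq n-1$. With $t=|X|$ and a suitable normalization of $\phi$,
$$
Q(g(t)\phi)=\int_0^\infty\Bigl(g^2+\frac{\kappa g^2}{t^2}-(g')^2\Bigr)t^{n-1}e^{-\frac{t^2}2}dt .
$$
If $n\leq6$, then $\kappa$ exceeds the Hardy constant $(n-2)^2/4$. There would be infinitely many $g$, with disjoint supports near $t=0$, for which $Q>0$. Hence $n\geq7$.

\noindent
Now the functions $N_b$ and $t^{-1}h(t)\phi$, with $h$ in the span of $1$ and $t^2$, belong to $\mathcal H$. Integration by parts gives
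$$
Q(t^{-1}h\phi)=\int_0^\infty\Bigl(2h^2-(h')^2+\frac{\kappa-n+3}{t^2}h^2\Bigr)t^{n-3}e^{-\frac{t^2}2}dt .
$$
The functions $1$ and $t^2-(n-2)$ are eigenfunctions of $-\partial_t^2-(\frac{n-3}t-t)\partial_t$ with eigenvalues $0$ and $2$. So the integral of the first two terms is non-negative, and $Q(t^{-1}h\phi)>0$ for $h\neq0$. Finally, $(\Delta_\Gamma+S_\Gamma)N_b=0$, so $N_b$ is orthogonal to $\phi$ on $\Gamma$. Hence $Q(t^{-1}h\phi,N_b)=0$, while $Q(N_b)=\int N_b^2\rho\,d\mu>0$ for $b\neq0$. Again we obtain a subspace of dimension $n+3$.
\end{proof}

\begin{proposition}\label{prop:deform}
If a regular self-shrinker $M$ has index at least $n+3$, then there is a sweepout of height at most $C$ for some $C<F(M)$.
\end{proposition}

\begin{proof}
The linear conditions
\begin{equation}\label{eq:orth}
\int_M(\tau+\langle a,X\rangle)L\phi\,\rho\,d\mu=0\quad\text{for all }a\in\R^{n+1},\ \tau\in\R
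\end{equation}
are $n+2$ in number. So they hold for some $\phi\in C_c^\infty(M)$ with $Q(\phi)>0$. For small $z$, let $M_z$ be the admissible hypersurface parametrized by $X+z\phi N$. For $p=(a,\tau)\in B\times\R$, put
$$
G(z,p)=e^{-\frac{\tau^2}2}\int_{M_z}J_1(X,\sigma)\rho\,d\mu,
$$
where $J_1$ and $\sigma$ are formed on $M_z$ with $\lambda=0$. Below, $c$, $c'$ and $C_1$ denote positive constants depending only on $M$ and $\phi$.

\medskip\noindent
{\bf Step 1.} We claim that
\begin{equation}\label{eq:G0}
G(0,p)\leq F(M)-c\min(1,|p|^2).
\end{equation}
On $M$ we have $J_1=\prod_i(1-\sigma\kappa_i)_+e^{\sigma\kappa_i}\leq1$. This gives the claim for $|\tau|\geq1$. Let $|\tau|\leq1$. Choose a relatively compact open set $U\subset M$ on which $S$ has a positive lower bound. Since $(1-s)_+e^s\leq1-c\min(1,s^2)$, we have $J_1\leq1-c\min(1,\sigma^2)$ on $U$.

\noindent
Put $\ell=\tau\sqrt{1-|a|^2}+\langle a,X\rangle$. Then $|\sigma|\geq|\ell|/2$, and $\ell$ is uniformly bounded on $U$. As $U$ is not contained in a hyperplane,
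$$
\int_U\ell^2\rho\,d\mu\geq c\bigl(\tau^2(1-|a|^2)+|a|^2\bigr)\geq\frac c2|p|^2 .
$$
This proves \eqref{eq:G0}.

\medskip\noindent
{\bf Step 2.} The difference $R(z,p)=G(z,p)-G(0,p)$ is an integral over the support of $\phi$. It is therefore smooth near $(0,0)$, and $R(0,p)=0$. Under the variation $\phi N$, the derivative of $H+\langle X,N\rangle$ is $L\phi$. Hence
$$
R(z,0)=F(M_z)-F(M)=-\tfrac12Q(\phi)z^2+O(z^3).
$$
The derivative of $R(z,\cdot)$ at $0$ in the direction $(a,\tau)$ is
$$
-\int_{M_z}(\tau+\langle a,X\rangle)(H+\langle X,N\rangle)\rho\,d\mu,
$$
which is $O(z^2)$ by \eqref{eq:orth}. Thus $\partial_zR(0,p)=O(|p|^2)$. By Taylor's formula, there is $\delta\in(0,1)$ such that
\begin{equation}\label{eq:R}
R(z,p)\leq C_1|z||p|^2-cz^2\qquad\text{for }|z|,|p|\leq\delta .
\end{equation}

\noindent
{\bf Step 3.} Let $\chi:\overline B\to[0,1]$ be continuous, equal to $1$ for $|a|\leq\delta/4$, and equal to $0$ for $|a|\geq\delta/2$. Put $z(a)=z_0\chi(a)$ with a small $z_0>0$. We estimate $G=G(z(a),p)$ in three regions.

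\noindent
If $|a|\geq\delta/2$, then $z(a)=0$, and $G\leq F(M)-c\delta^2/4$ by \eqref{eq:G0}.

\noindent
If $|a|,|\tau|\leq\delta/2$ and $z_0$ is small, then \eqref{eq:G0} and \eqref{eq:R} give
$$
G\leq F(M)-c'|p|^2-c'z(a)^2\leq F(M)-c'\min(\delta^2/16,z_0^2).
$$

\noindent
Finally, let $|a|\leq\delta/2\leq|\tau|$. On $M_z$ the function $H+\langle X,N\rangle$ is $O(z_0)$ and is supported in a fixed compact set. Hence
$$
J_1\leq e^{-\sigma(H+\langle X,N\rangle)}\leq e^{C_1z_0(1+|\tau|)} .
$$
Also $F(M_z)\leq F(M)$. For small $z_0$ we get $G\leq e^{-\delta^2/16}F(M)$.

\noindent
Therefore $C=\sup_pG(z(a),p)<F(M)$. Define $w_a$ as in section 3, using the hypersurface $M_{z(a)}$. The signed distance to $M_z$ is continuous in $z$, and $z(a)=0$ near $\partial B$. So $\{w_a\}$ is a sweepout by Lemma \ref{lem:bdry}. Its height is at most $C$ by Lemma \ref{lem:jac}.
\end{proof}

\section{The least height of a sweepout}

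\noindent
Let $\mathcal S_n$ be the set of $n$-dimensional weak self-shrinkers other than hyperplanes of multiplicity one. We first recall two standard facts. The second is a form of Huisken's monotonicity formula \cite{H}; see also \cite[Section 7]{CM}.

\begin{lemma}\label{lem:dens}
A weak self-shrinker $V$ satisfies $\int|X|^2\rho\,d\|V\|\leq C(n)F(V)$. Its density satisfies $\Theta(V,x_0)\leq F(V)$ at every point $x_0$.
\end{lemma}

\begin{proof}
For the first inequality, take $\xi=\chi(|X|/R)X$ in \eqref{eq:first}, with a cut-off function $\chi$. For the second, let $0\leq s<1$ and $t=1-s^2$, and put
$$
\rho_s=(2\pi t)^{-\frac n2}e^{-\frac{|X-sx_0|^2}{2t}}=t^{-\frac n2}e^{\frac{|x_0|^2}2-\frac{|x_0-sX|^2}{2t}}\rho .
$$
The second expression justifies taking $\xi=(x_0-sX)\rho_s/\rho$ in \eqref{eq:first}. This gives
$$
\frac d{ds}\int\rho_s\,d\|V\|=-\frac s{t^2}\int|(x_0-sX)^\perp|^2\rho_s\,d\|V\|\leq0 .
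$$
Since $1-s=o(\sqrt t)$ as $s\to1$, the limit of $\int\rho_s\,d\|V\|$ is at least $\Theta(V,x_0)$.
\end{proof}

\begin{theorem}\label{thm:shrinker}
Let $n\geq2$. Every $V\in\mathcal S_n$ satisfies $F(V)\geq\Lambda_n$, with equality only for $S^n(\sqrt n)$. Consequently, if a sweepout has height at most $C$, then $C\geq\Lambda_n$.
\end{theorem}

\begin{proof}
The last assertion follows from the first and Theorem \ref{thm:minmax}. We prove the first by induction on $n$. Put $\nu_n=\inf_{\mathcal S_n}F$, so that $\nu_n\leq\Lambda_n<3/2$. A point of the support of $V$ is called singular if $V$ is not a smooth hypersurface of multiplicity one near it.

\medskip\noindent
{\bf Step 1.} If $V\in\mathcal S_n$ splits as $V'\times\R$, then $F(V)>\Lambda_n$.

\noindent
Indeed, $V'\in\mathcal S_{n-1}$ and $F(V')=F(V)$. For $n\geq3$ we use the induction hypothesis and $\Lambda_{n-1}>\Lambda_n$. Let $n=2$. At a singular point, the one-dimensional varifold $V'$ has density at least $3/2$. If there is no singular point, then $V'$ consists of embedded self-shrinking curves, and these are lines or the unit circle (see \cite{AL} and \cite[Section 10]{CM}). In either case $F(V')\geq3/2>\Lambda_2$.

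\medskip\noindent
{\bf Step 2.} Let $V\in\mathcal S_n$ and $F(V)\leq\Lambda_n$. Then either $V$ is a properly embedded regular self-shrinker, or there is a regular cone $M$ with $F(M)\leq F(V)$.

\noindent
Suppose that $V$ has no singular point. Each component has $F\geq1$ by Lemma \ref{lem:dens}. So $V$ is connected, and the first alternative holds.

\noindent
Suppose that $x_0$ is singular, and let $\mathbf C$ be a tangent cone at $x_0$. It is a stationary integral cone. By Allard's regularity theorem it is not a hyperplane of multiplicity one. Thus $\mathbf C\in\mathcal S_n$, and $F(\mathbf C)=\Theta(V,x_0)\leq F(V)$. If $\mathbf C$ had a singular point other than the origin, a tangent cone there would belong to $\mathcal S_n$, would split off a line, and would have $F\leq\Lambda_n$. This is excluded by Step 1. So the link of $\mathbf C$ is smooth and embedded. It is connected because $F(\mathbf C)<2$. Hence $\mathbf C$ is a regular cone.

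\medskip\noindent
{\bf Step 3.} By Proposition \ref{prop:sweep} and Theorem \ref{thm:minmax}, every regular self-shrinker has $F\geq1+\eta$. By Step 2, $\nu_n\geq1+\eta$. By Allard's compactness theorem and the first part of Lemma \ref{lem:dens}, a minimizing sequence in $\mathcal S_n$ has a subsequence which converges to a weak self-shrinker with $F=\nu_n$. The limit belongs to $\mathcal S_n$, since $\nu_n>1$.

\noindent
Now let $V\in\mathcal S_n$ be any minimizer, and let $M$ be the regular self-shrinker given by Step 2. Then $F(M)=\nu_n$. By Step 1, $N_b\not\equiv0$ for $b\neq0$. If the index of $M$ were at least $n+3$, then Proposition \ref{prop:deform} and Theorem \ref{thm:minmax} would give a weak self-shrinker with $1<F<\nu_n$, which is impossible.

\noindent
By Lemma \ref{lem:index}, $M$ is not a cone, so that $M=V$, and $H$ does not change sign. Colding and Minicozzi \cite[Theorem 0.17]{CM} proved that a complete embedded self-shrinker with polynomial area growth and $H\geq0$ is one of the $S^k(\sqrt k)\times\R^{n-k}$. Since $M$ does not split, $V=S^n(\sqrt n)$.
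\end{proof}

\begin{remark}
The value $\Lambda_n$ is isolated, as predicted in \cite{CIMW}. Indeed, let $V_j\in\mathcal S_n$ and $F(V_j)\to\Lambda_n$. By Step 3, $V_j$ converges to $S^n(\sqrt n)$. By Allard's theorem, for large $j$ it has a compact smooth component with $H>0$, which is the sphere by \cite{H}. Any further part of $V_j$ would add at least $1$ to $F$.
\end{remark}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:beta}]
By Theorem \ref{thm:shrinker}, Proposition \ref{prop:sweep} and \eqref{eq:amgm},
\begin{equation}\label{eq:chain}
\begin{aligned}
\Lambda_n&\leq\Bigl(\frac\beta{2\pi}\Bigr)^{\frac n2}e^{\frac{\beta\lambda^2}2}\int_Mm_\beta\,e^{-\frac{\beta|X|^2}2}d\mu\\
&\leq(2\pi\beta)^{-\frac n2}e^{n(\beta-1)+\frac{\beta\lambda^2}2}Z_\beta(M).
\end{aligned}
\end{equation}
Substituting the value of $\Lambda_n$, we obtain \eqref{eq:beta}.
\end{proof}

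\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $r$ be $r_-$ or $r_+$, so that $\lambda^2=(n/r-r)^2$. A direct computation shows that the quotient of $Z_\beta(S^n(r))$ by the right-hand side of \eqref{eq:beta} equals
\begin{equation}\label{eq:quot}
\bigl(s^{-1}e^{s-1}\bigr)^{\frac n2},\qquad s=\frac{n\beta}{r^2}.
\end{equation}
This is $1$ exactly when $\beta=r^2/n$. Hence Theorem \ref{thm:beta} gives the two inequalities at the end points $\beta=r_\pm^2/n$. Since $r_-^2/n\leq1\leq r_+^2/n$, Lemma \ref{lem:mono} extends them to the stated ranges. The same lemma shows that equality for some $\beta$ in one of the ranges implies equality at its end point. So assume that equality holds in \eqref{eq:beta} for $\beta=r_-^2/n$ or $\beta=r_+^2/n$.

\medskip\noindent
{\bf Case 1: $\lambda\neq0$.}

\noindent
Then $\beta\neq1$. By \eqref{eq:chain}, $m_\beta=\beta^{-n}e^{n(\beta-1)}$ almost everywhere on $M$. The supremum which defines $m_\beta(X)$ is attained. Indeed, $J_\beta\equiv1$ if $A=0$. If $A\neq0$, then $J_\beta\to0$ as $|\sigma|\to\infty$, because either some factor $(1-\sigma\kappa_i)_+$ vanishes eventually, or $\sigma H\to-\infty$.

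\noindent
Thus, at almost every point, there is $\sigma$ with $\sigma\kappa_i=1-1/\beta\neq0$ for all $i$. So $M$ is totally umbilical, and it is a round sphere. By \eqref{eq:lam} it is $S^n(r_-)$ or $S^n(r_+)$. By \eqref{eq:quot} its radius is $\sqrt{n\beta}$.

\medskip\noindent
{\bf Case 2: $\lambda=0$.}

\noindent
Then $\beta=1$ and $F(M)=\Lambda_n$. By Theorem \ref{thm:shrinker}, $M=S^n(\sqrt n)$.
\end{proof}

\noindent
Corollary \ref{cor:area} follows by applying Theorem \ref{thm:main} with $\beta=0$ to each component.

\begin{proof}[Proof of Corollary \ref{cor:iso}]
Put $K=e^{\lambda^2/2}F(M)$, so that $K\geq\Lambda_n$ by Theorem \ref{thm:beta}. We use Lemma \ref{lem:jac} with $a=0$ and $\beta=1$. Here $w_0=d+\lambda$ and $J_1\leq1$. It follows that $\{d>0\}$ and $\{d<0\}$ have Gaussian measures at most $K\Phi(\lambda)$ and $K\Phi(-\lambda)$, respectively. Hence $v/K\leq\Phi(|\lambda|)\leq1/2$. Since $I$ is increasing on $(0,1/2]$,
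$$
F(M)=K\,I(\Phi(|\lambda|))\geq K\,I(v/K).
$$
The function $I$ is concave and $I(0)=0$, so the right-hand side is non-decreasing in $K$.
\end{proof}

\section{Stable compact $\lambda$-hypersurfaces}

\noindent
We close by showing that stability cannot replace least area in the characterization of spheres. Let $M$ be a compact $\lambda$-hypersurface. We recall from \cite[Theorems 6.1 and 7.1]{CW} the second variations which enter the two notions of stability studied there. Put
$$
Q_\lambda(f)=\int_M\bigl(|\nabla f|^2-(S+1-\lambda^2)f^2\bigr)\rho\,d\mu .
$$
The hypersurface is {\it weakly stable} if $Q_\lambda(f)\geq0$ whenever $\int_Mf\rho\,d\mu=0$. It is {\it $\mathcal F$-stable} if, for every $f$, the center and the scale can be varied so that the second variation of the $\mathcal F$-functional is non-negative. When the scale is fixed and the center moves with velocity $y$, this second variation is a positive multiple of
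\begin{equation}\label{eq:Fvar}
Q_\lambda(f)+2\int_M\langle N-\lambda X,y\rangle f\rho\,d\mu+\int_M\bigl(\langle X,y\rangle^2-|y|^2\bigr)\rho\,d\mu .
\end{equation}

\begin{proposition}
For every $n\geq2$, there are compact strictly convex $\lambda$-hypersurfaces in $\R^{n+1}$ which are both $\mathcal F$-stable and weakly stable, but are not round spheres.
\end{proposition}

\begin{proof}
Consider the radial graphs $(R+\phi(\theta))\theta$, $\theta\in S^n(1)$, where $\phi\in C^{2,\alpha}$ is small and $O(n)$-invariant. With the inner normal, put
$$
\mathcal P(R,\phi)=H+\langle X,N\rangle-\frac nR+R .
$$
Then $\mathcal P(R,0)=0$, and $D_\phi\mathcal P(R,0)=-R^{-2}(\Delta_{S^n}+n+R^2)$. At $R^2=2n+6$, the kernel of this operator is spanned by the zonal harmonic $\phi_3$ of degree three, and its range is the orthogonal complement of $\phi_3$. Moreover $\partial_RD_\phi\mathcal P(R,0)\phi_3=-2\phi_3/R$ is not in the range.

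\noindent
The theorem of Crandall and Rabinowitz \cite{CR} on bifurcation from a simple eigenvalue gives solutions $\phi=s\phi_3+o(s)$ with $R^2\to2n+6$ as $s\to0$. For small $s\neq0$, they are smooth strictly convex $\lambda$-hypersurfaces. They are not round, because a round sphere which satisfies \eqref{eq:lam} is centered at the origin.

\noindent
On the limit sphere we have $|X|^2>n+1$ and
$$
S+1<\frac32<\frac{(n+6)^2}{2n+6}=\lambda^2 .
$$
So $|X|^2>n+1$ and $S+1<\lambda^2$ also hold for small $s$. The second inequality gives $Q_\lambda\geq0$, and hence weak stability. By the first, the last term in \eqref{eq:Fvar} is a quadratic form in $y$ with positive trace. For each $f$ we can therefore choose $y$ so that \eqref{eq:Fvar} is positive. This gives $\mathcal F$-stability.
\end{proof}

\end{document}
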